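\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\BZ}{\mathbb Z}
\newcommand{\BC}{\mathbb C}
\newcommand{\BF}{\mathbb F}
\newcommand{\CO}{\mathcal O}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\lcm}{lcm}

\begin{document}
\title[A polynomial bound in the conjecture of Ghys]
{A polynomial bound in the conjecture of Ghys on finite groups acting on a manifold}
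\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A finite group acting smoothly and effectively on a connected $d$-manifold has a nilpotent normal subgroup of index at most $(bt+1)^{c(d)}$, where $b$ is the total Betti number and $t$ is the order of the torsion in homology. This is the conjecture of Ghys with a bound of Hurwitz type, and it is optimal up to the exponent. We also replace the rank bound of Mann and Su by a logarithmic one.
\end{abstract}

\section{Introduction}

How large can a finite group of symmetries of a manifold be, compared with the homology of the manifold? For an orientable closed surface of genus $g\ge2$, Hurwitz bounds the order of an orientation preserving group by $84(g-1)$. In general the order is unbounded, as the torus shows, and so is the smallest index of an abelian subgroup \cite{CPS0}. Ghys conjectured that the index of a nilpotent subgroup can be bounded, and this was confirmed by Csik\'os, Pyber and Szab\'o.

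\begin{thm}[\cite{CPS}]\label{thm:CPS}
Let $M$ be a compact smooth manifold. Every finite subgroup of its diffeomorphism group has a nilpotent normal subgroup whose index is bounded in terms of $M$.
\end{thm}

Their proof depends on the bounds of Csik\'os, Mundet i Riera, Pyber and Szab\'o \cite{CMPS} on the rank and on the number of stabilizers. It also passes to the kernel of the action on homology, using Minkowski's theorem. A finite subgroup of $\GL_b(\BZ)$ can have order $2^b\,b!$, so any bound obtained in this way is superexponential in the Betti numbers. We show that in each dimension the true bound is polynomial, as it is for surfaces.

\begin{defn}
Let $M$ be a space such that $H_*(M;\BZ)$ is finitely generated. Write $b(M)$ for the rank of this group and $t(M)$ for the order of its torsion subgroup, and put
\[
\beta(M)=b(M)\,t(M)+1 .
\]
\end{defn}

\begin{thm}\label{thm:main}
For every $d$ there is a number $c(d)$ with the following property. Let $M$ be a connected smooth $d$-manifold such that $H_*(M;\BZ)$ is finitely generated. Then every finite group acting smoothly and effectively on $M$ has a nilpotent normal subgroup of index at most $\beta(M)^{c(d)}$.
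\end{thm}

\begin{rem}
Only the exponent can be improved. A nonabelian finite simple group $G$ has two generators, so it acts freely on a surface $S$ of genus $|G|+1$, and $\beta(S)=2|G|+5$. Products with spheres give such examples in all dimensions $d\ge2$. The factor $t(M)$ cannot be omitted, because every finite group acts freely on a rational homology $3$-sphere \cite{CL}.
\end{rem}

In particular, a finite group without nontrivial abelian normal subgroups can act effectively on $M$ only if its order is at most $\beta(M)^{c(d)}$. We also obtain a polynomial form of the Jordan property that Mundet i Riera \cite{Mu19} proved for manifolds of nonzero Euler characteristic.

\begin{cor}\label{cor:Jordan}
Let $M$ be a closed connected smooth $d$-manifold with $\chi(M)\ne0$. Every finite group acting smoothly and effectively on $M$ has an abelian subgroup of index at most $d!\,|\chi(M)|\,\beta(M)^{c(d)}$.
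\end{cor}

The \emph{rank} $\rk G$ of a finite group is the least number of elements that suffices to generate each of its subgroups. The rank bounds of Mann and Su \cite{MS} and of \cite[Theorems 1.8 and 3.6]{CMPS} grow like a power of the Betti numbers. The first step in our proof is a logarithmic bound. For elementary abelian groups it holds for continuous actions.

\begin{thm}\label{thm:rank}
\begin{enumerate}[(a)]
\item If $\BZ_p^r$ acts continuously and effectively on a connected topological $d$-manifold $M$ with $B=\dim H_*(M;\BF_p)<\infty$, then
\[
r\le 2d+(d+1)\log_pB .
\]
\item A group $G$ as in Theorem~\ref{thm:main} has rank at most $c'(d)\log\beta(M)$, where $c'(d)$ depends only on $d$.
\end{enumerate}
\end{thm}

Regular covers of surfaces show that the logarithmic order is correct. For free actions and $p=2$, VandeBogert \cite{VB} recently proved Carlsson's conjecture $r\le\log_2B$, and he announces there the bound $r\le(p-1)\log_pB$ for all primes, in joint work with Walker. Those bounds do not involve the dimension. Ours does, so it does not settle Carlsson's conjecture for odd $p$. Its advantage is uniformity in $p$, which Theorem~\ref{thm:main} requires.

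Our main tool is Lemma~\ref{lem:norm}: if a direct product of sufficiently many groups acts freely, then the homology contains a nonzero projective module of one of the factors. It is in the tradition of the inequalities of Browder \cite{Br}, Carlsson \cite{Ca} and Avramov, Buchweitz, Iyengar and Miller \cite{ABIM}, which count nonzero homology groups or Loewy layers. The lemma gives polynomial bounds one prime at a time. Multiplying such bounds would destroy polynomial growth, and much of the work goes into showing that the contributions of different primes to the homology multiply as well. The study of coprime automorphisms by a spectral sequence, and the use of the Fitting subgroup, follow the plan of \cite{CPS}. We do not use Theorem~\ref{thm:CPS} itself. Like \cite{CPS}, we use the classification of finite simple groups.

Smoothness serves only to obtain a free action on a frame bundle. We make no claim about Theorem~\ref{thm:main} for continuous actions, and we have not tried to optimize the exponent. For background and related problems see \cite{Mu23}.

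\begin{question}
Does Theorem~\ref{thm:main} hold with a bound of the form $C(d)\,\beta(M)^{c}$, where $c$ is an absolute constant?
\end{question}

Section~\ref{sec:prelim} contains the main lemma and some facts about group cohomology and frame bundles. In Section~\ref{sec:rank} we bound ranks and abelian sections and prove Theorem~\ref{thm:rank}. Theorem~\ref{thm:main} is proved for soluble groups in Section~\ref{sec:soluble} and for all groups in Section~\ref{sec:general}. Corollary~\ref{cor:Jordan} is deduced in Section~\ref{sec:cor}.

\section{Preliminaries}\label{sec:prelim}

All abstract groups are finite unless they are homology or linear groups. A \emph{section} of a group is a quotient of a subgroup. We write $F(G)$ and $\Phi(G)$ for the Fitting and Frattini subgroups, and $\exp A$ for the exponent of $A$. Logarithms without a base are natural. For a module or complex $C$ over $A$, the coinvariants are denoted by $C_A$. When a field $\BF$ of characteristic $p$ is fixed, $\Pi(A)$ is the projective cover of the trivial $\BF A$-module. If $A$ is a $p$-group, then $\Pi(A)=\BF A$.

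\subsection{Norm elements}

\begin{defn}
A bounded complex of $\BF A$-modules \emph{has layers} $L_1,\dots,L_\ell$ if its homology modules have filtrations by submodules whose successive quotients, taken together, are $L_1,\dots,L_\ell$. Zero layers are allowed.
\end{defn}

Refining the canonical truncations and numbering the layers suitably, we then obtain subcomplexes
\begin{equation}\label{eq:filtration}
C=C^{(0)}\supseteq C^{(1)}\supseteq\dots\supseteq C^{(\ell)}=0
\end{equation}
such that $C^{(j-1)}/C^{(j)}$ is quasi-isomorphic to $L_j$ placed in one degree.

\begin{lem}\label{lem:norm}
Let $A=A_1\times\dots\times A_\ell$, and let $C$ be a bounded complex of projective $\BF A$-modules with layers $L_1,\dots,L_\ell$. If $H_*(C_A)\ne0$, then for some $j$ the module $L_j$ has an $\BF A_j$-submodule isomorphic to $\Pi(A_j)$.
\end{lem}

If $A$ is a $p$-group, the hypothesis $H_*(C_A)\ne0$ follows from $H_*(C)\ne0$, because $\BF A$ has a filtration by trivial modules.

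\begin{proof}
The norm element $\widehat A_j=\sum_{a\in A_j}a$ spans the socle of a summand $\Pi(A_j)$ of $\BF A_j$. If $\widehat A_jx\ne0$ for some $x\in L_j$, then $u\mapsto ux$ is injective on that summand. So we assume that $\widehat A_jL_j=0$ for all $j$, and derive a contradiction.

Let $P_j\to\BF$ be a resolution by finitely generated free $\BF A_j$-modules that starts with $\BF A_j$, and let $\BF\to I_j$ be its dual. The composite $\nu_j\colon P_j\to I_j$ is a quasi-isomorphism. It is multiplication by $\widehat A_j$ in degree $0$, and it vanishes in the other degrees. For a bounded complex $Y$ of $\BF A$-modules and $0\le j\le\ell$ put
\[
T_j(Y)=\big(Y\otimes I_1\otimes\dots\otimes I_j\otimes P_{j+1}\otimes\dots\otimes P_\ell\big)_A ,
\]
forming total complexes with direct sums. The tensor product of the last $\ell$ factors is free over $\BF A$ in each degree, and $Y$ is bounded. Hence $T_j$ is exact and preserves quasi-isomorphisms. The map $\nu_j$ induces a natural transformation $T_{j-1}\to T_j$.

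Since $C$ is bounded and projective, all the maps $T_{j-1}(C)\to T_j(C)$ are quasi-isomorphisms, and $T_0(C)$ is quasi-isomorphic to $C_A$. On the other hand, the map $(L_j\otimes P_j)_{A_j}\to(L_j\otimes I_j)_{A_j}$ is multiplication by $\widehat A_j$ on $L_j$, so it is zero. Thus $T_{j-1}(L_j)\to T_j(L_j)$ is zero. In the notation of \eqref{eq:filtration}, the image of a homology class of $T_{j-1}(C^{(j-1)})$ in $T_j(C^{(j-1)})$ therefore comes from $T_j(C^{(j)})$. By induction, the isomorphism $H_*(T_0C)\to H_*(T_\ell C)$ factors through $H_*(T_\ell C^{(\ell)})=0$. This contradicts $H_*(C_A)\ne0$.
\end{proof}

We apply the lemma to sections by means of the following observation.

\begin{lem}\label{lem:quotient}
Let $N\lhd H$, and let $C$ be a complex of projective $\BF H$-modules in degrees $0,\dots,D$ with $m$ layers. Then $C_N$ is a complex of projective $\BF[H/N]$-modules with $m(D+1)$ layers. Each of these is a subquotient of $H_a(N;L)$ for some $a\le D$ and some layer $L$ of $C$.
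\end{lem}

\begin{proof}
The homology of $C_N$ is the hyperhomology $H_*(N;C)$, and it vanishes above degree $D$. Apply the long exact sequences of the filtration \eqref{eq:filtration}.
\end{proof}

\subsection{Two estimates from group theory}

The first estimate is a weak form of a bound of Symonds \cite{Sy}. We recall the argument.

\begin{lem}\label{lem:homology}
A $p$-group $N$ of rank at most $\rho$, where $\rho\ge1$, satisfies $\dim H_a(N;\BF_p)\le(3\rho^2)^a$ for all $a$.
\end{lem}

\begin{proof}
By \cite[Theorem 2.13]{DDMS}, $N$ has a powerful normal subgroup $V$ of index $p^n$ with $n\le\rho(\lceil\log_2\rho\rceil+1)$. Filter $\BF_pV$ by the powers of the augmentation ideal. The graded ring is the restricted enveloping algebra of the Jennings Lie algebra \cite{Qu}, which is abelian because $V$ is powerful. So it is a tensor product of at most $\rho$ truncated polynomial algebras. Consequently the Poincar\'e series of $V$ is bounded coefficientwise by $(1-x)^{-\rho}$. By the Lyndon--Hochschild--Serre spectral sequence, that of $N$ is bounded by $(1-x)^{-\rho-n}$. Finally $\rho+n\le3\rho^2$.
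\end{proof}

\begin{defn}
For a group $A$, let $\alpha(A)$ be the sum of $\log|L|$ over those composition factors $L$ of $A$ that are alternating groups of degree at least $5$, counted with multiplicity.
\end{defn}

\begin{lem}\label{lem:cover}
There is an absolute constant $\epsilon>0$ such that, over $\BF_2$, every group $A$ satisfies $\log\dim\Pi(A)\ge\epsilon\,\alpha(A)$.
\end{lem}

\begin{proof}
Let $N\lhd A$. The module $\Pi(A)_N$ is projective over $A/N$ and maps onto $\BF_2$. Its dimension is the multiplicity of $\Pi(N)$ as a summand of $\Pi(A)|_N$. Hence $\dim\Pi(A)\ge\dim\Pi(N)\dim\Pi(A/N)$, and it suffices to treat $A=\Alt(m)$. As $\dim\Pi(A)\ge2$ for these groups, we may assume that $m$ is large.

Let $a=2^j-1$ be as large as possible with $a^2\le m-2$. Then $\Sym(a^2)\le A$, so $\dim\Pi(A)\ge\dim\Pi(\Sym(a^2))$. By \cite[Theorem 24.4]{Ja}, the Specht module $S^\mu$ over $\BF_2$ has a trivial submodule if $\mu_i\equiv-1$ modulo the least power of $2$ exceeding $\mu_{i+1}$, for all $i$. This holds for the square partition $\mu=(a,\dots,a)$ of $a^2$. Brauer reciprocity and the hook formula now give
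\[
\dim\Pi(\Sym(a^2))\ge\dim S^\mu\ge\frac{(a^2)!}{(2a)^{a^2}}\ge\Big(\frac a{2e}\Big)^{a^2}.
\]
Since $a^2\ge m/5$, the lemma follows.
\end{proof}

\subsection{The frame bundle}

From now on, except in the proof of Theorem~\ref{thm:rank}(a), $M$ and $G$ are as in Theorem~\ref{thm:main}, and $d\ge1$. We abbreviate $b(M),t(M),\beta(M)$ to $b,t,\beta$, and set
\[
D=d+d^2,\qquad \ell=3(d+1)(D+1)^2 .
\]
The letter $c$ denotes a number depending only on $d$, which may change from line to line. Since $\beta\ge2$, constant factors can be absorbed into $\beta^c$.

\begin{lem}\label{lem:frame}
There is a complex $C$ of free $\BZ G$-modules in degrees $0,\dots,D$ with the following properties for every field $\BF$.
\begin{enumerate}[(a)]
\item Each $H_n(C\otimes\BF)$ has a filtration with $d+1$ quotients, all of them subquotients of direct sums of copies of the $\BF G$-module $H_*(M;\BF)$. Moreover $H_0(C\otimes\BF)=\BF$, and $\dim H_*(C\otimes\BF)\le2^d\dim H_*(M;\BF)$.
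\item If $e\in\BF G$ is an idempotent and $eH_*(M;\BF)\ne0$, then $eH_*(C\otimes\BF)\ne0$.
\end{enumerate}
\end{lem}

\begin{proof}
We use the standard passage to frames. Choose an invariant Riemannian metric, and let $X\to M$ be the bundle of unitary frames of $TM\otimes\BC$. An isometry of a connected manifold that fixes a frame is the identity, so $G$ acts freely on the $D$-manifold $X$. Lift a triangulation of $X/G$ to $X$, and let $C$ be its chain complex.

The group $\mathrm U(d)$ is connected. Hence the Serre spectral sequence has $E^2=H_*(M;\BF)\otimes H_*(\mathrm U(d);\BF)$, with $G$ acting on the first factor only. This gives (a). If $a$ is the least degree with $eH_a(M;\BF)\ne0$, then $eE^2_{a,0}$ survives, which gives (b).
\end{proof}

We keep this complex $C$ for the rest of the paper.

\section{Bounds on the rank and on abelian sections}\label{sec:rank}

The next proposition combines the estimates given by Lemma~\ref{lem:norm} at different primes. For a nilpotent group $Q$ we denote by $Q_p$ its Sylow $p$-subgroup, and by $Q_{p'}$ the complement of $Q_p$.

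\begin{prop}\label{prop:primes}
Let $Q\le G$ be nilpotent, let $\rho_p=\rk Q_p$, and let $\pi$ be a set of primes dividing $|Q|$. Suppose that, for each $p\in\pi$, some section of $Q_p$ is a direct product of $\ell$ groups of order at least $a_p$. Then
\[
\prod_{p\in\pi}a_p\le\beta^2\prod_{p\in\pi}(3\rho_p^2)^{2D}.
\]
\end{prop}

\begin{proof}
Put $W=H_*(M;\BC)$. Fix $p\in\pi$, and let $\psi$ be an irreducible character of $Q_{p'}$ that occurs in $W$. Let $\sigma(\psi)$ be the sum of $\chi(1)^2$ over the distinct irreducible characters $\chi$ of $Q_p$ for which $\chi\otimes\psi$ occurs in $W$. Let $t_p$ be the $p$-part of $t$, and put $h_p=(3\rho_p^2)^D$. We first show that
\begin{equation}\label{eq:oneprime}
a_p\le h_p^2\,t_p^2\,\sigma(\psi).
\end{equation}

Let $\CO$ be the localization of $\BZ[\zeta]$ at a prime over $p$, where $\zeta$ is a primitive $|Q|$-th root of unity, and let $\BF$ be its residue field. Let $e\in\CO Q_{p'}$ be the central idempotent of $\psi$. Then $C'=e(C\otimes\BF)$ is a complex of projective $\BF Q_p$-modules, and its homology is nonzero by Lemma~\ref{lem:frame}(b).

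Let $T$ be the torsion subgroup of $H_*(M;\BZ)$, and $\Lambda$ the quotient by $T$. The module $eH_*(M;\BF)$ has a filtration with quotients
\[
e(\Lambda\otimes\BF),\qquad e(T\otimes\BF),\qquad e\Tor(T,\BF).
\]
The image of $\CO Q_p$ in the endomorphisms of the lattice $e(\Lambda\otimes\CO)$ has rank $\sigma(\psi)$, and the other two modules have dimension at most $t_p$. So $\BF Q_p$ acts on each of the three through an algebra of dimension at most $s=t_p^2\sigma(\psi)$. By Lemma~\ref{lem:frame}(a), $C'$ has $3(d+1)(D+1)$ layers, in which every cyclic submodule has dimension at most $s$.

Let $H/N$ be the given section of $Q_p$, let $L$ be one of these layers, and let $a\le D$. By Lemma~\ref{lem:homology}, the minimal free resolution of $\BF$ over $\BF N$ has rank at most $h_p$ in degree $a$. A class in $H_a(N;L)$ is thus represented by a cycle with at most $h_p$ coordinates in $L$. It comes from $H_a(N;L')$, where $L'$ is the $\BF H$-submodule generated by these coordinates. We have $\dim L'\le h_ps$ and $\dim H_a(N;L')\le h_p^2s$. By Lemma~\ref{lem:quotient}, $C'_N$ therefore has $\ell$ layers whose cyclic submodules have dimension at most $h_p^2s$. Its homology is nonzero, and Lemma~\ref{lem:norm} yields \eqref{eq:oneprime}.

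For $\omega\subseteq\pi$, let $\sigma_\omega$ be the sum of the squared degrees of the distinct irreducible constituents of $W$ restricted to $\prod_{q\in\omega}Q_q$. Let $p\in\pi\setminus\omega$. Each such constituent $\theta$ lies under a constituent $\psi$ of $W|_{Q_{p'}}$. If $\chi\otimes\psi$ occurs in $W$, then so does $\chi\otimes\theta$. Hence \eqref{eq:oneprime} gives
\[
\sigma_{\omega\cup\{p\}}\ge\sigma_\omega\cdot a_p\,h_p^{-2}t_p^{-2}.
\]
Since $\sigma_\emptyset=1$ and $\sigma_\pi\le b^2$, the proposition follows.
\end{proof}

\begin{cor}\label{cor:sections}
\begin{enumerate}[(a)]
\item If $Q\le G$ is nilpotent and $\rho_p=\rk Q_p$, then the product of $p^{\rho_p}$ over the primes with $\rho_p\ge\ell$ is at most $\beta^c$.
\item Every abelian section $A$ of $G$ satisfies $|A|\le\beta^c(\exp A)^\ell$.
\end{enumerate}
\end{cor}

\begin{proof}
(a) Let $\rho_p\ge\ell$ and $x_p=p^{\rho_p}$. The Frattini quotient of a suitable subgroup of $Q_p$ has order $x_p$, so we may take $a_p=p^{\lfloor\rho_p/\ell\rfloor}\ge x_p^{1/(2\ell)}$. We have $(3\rho_p^2)^{2D}\le x_p^{1/(4\ell)}$ unless $x_p\le c$. The exceptional primes contribute a bounded factor. Proposition~\ref{prop:primes}, applied to the others, bounds their product by $\beta^{8\ell}$.

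(b) Write $A=H/N$, and choose $Q\le H$ minimal with $QN=H$. Then $Q\cap N\le\Phi(Q)$, so $Q$ is nilpotent, and $A_p$ is a quotient of $Q_p$. Let $q_1\ge q_2\ge\cdots$ be the orders of the cyclic factors of $A_p$, followed by ones. Grouping the factors by their index modulo $\ell$, we write $A_p$ as a product of $\ell$ groups of order at least $a_p=q_\ell q_{2\ell}\cdots$. Note that $|A_p|\le a_p^\ell q_1^\ell$. Apply Proposition~\ref{prop:primes} to the primes with $a_p>1$. They have $\rho_p\ge\ell$, and $3\rho_p^2\le x_p^3$. So (a) gives $\prod a_p\le\beta^c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
By Corollary~\ref{cor:sections}(a), all Sylow subgroups of $G$ have rank at most $c\log\beta$. The rank of a group exceeds the largest rank of its Sylow subgroups by at most one \cite{Gu,Lu}. This proves (b).

For (a) we may assume that $M$ has no boundary. We use the Smith theory collected in \cite{CMPS}, and write $\CO_p$ for orientation sheaves. Let $H$ be a maximal stabilizer. Then $\rk H\le d$ by \cite[Lemma 3.4]{CMPS}, and a complement $A$ of $H$ acts freely on $M^H$. Let $Y\ne\emptyset$ be the union of the components of $M^H$ of some fixed dimension. By \cite[Lemma 2.4 and Proposition 2.5]{CMPS} and Poincar\'e duality, $Y$ is a cohomology manifold of dimension at most $d$, and $0<\dim H_c^*(Y;\CO_p)\le B$.

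The hypercohomology of $A$ with coefficients in $R\Gamma_c(Y;\CO_p)$ is the equivariant cohomology of $Y$. By \cite[Proposition 2.7]{CMPS} it equals $H^*_c(Y/A;\CO_p)$, so it vanishes above degree $d$. Hence the minimal injective resolution of $R\Gamma_c(Y;\CO_p)$ over $\BF_pA$ is bounded. It is a complex of free modules with $d+1$ layers, each of dimension at most $B$. By Lemma~\ref{lem:norm}, $A$ contains no direct product of $d+1$ subgroups of order greater than $B$. Therefore $\rk A\le(d+1)(\lfloor\log_pB\rfloor+1)-1$, and (a) follows.
\end{proof}

\section{Proof of Theorem~\ref{thm:main} for soluble groups}\label{sec:soluble}

Corollary~\ref{cor:sections} leaves us with the task of bounding the orders of certain elements. We shall find an eigenvalue of large order on the homology of $M$. Put $J=(D+2)!$, and let $\mu_n$ denote the group of $n$-th roots of unity. For a set $\Theta$ of roots of unity, let $\Gamma(\Theta)$ be the group generated by the quotients of pairs of its elements.

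\begin{lem}\label{lem:elementary}
Let $\BF$ be algebraically closed of characteristic $p$. Let $g$, of order prime to $p$, act on an elementary abelian $p$-group $E$. Let $C'$ be a complex of $\BF[E\rtimes\langle g\rangle]$-modules in degrees $0,\dots,D$ which is projective over $\BF E$ and has nonzero homology. For each eigenvalue $\lambda$ of $g$ on $E\otimes\BF$, there is a set $\Theta$ of at most three eigenvalues of $g$ on $H_*(C')$ such that $\lambda^J\in\Gamma(\Theta)$.
\end{lem}

\begin{proof}
Choose $y$ in the radical of $\BF E$, but not in its square, with $gyg^{-1}=\lambda y$. Then $R=\BF[y]\cong\BF[y]/(y^p)$, and $\BF E$ is free over $R$. If $y$ acts nontrivially on $H_*(C')$, then $\lambda$ is a quotient of two eigenvalues and we are done. Otherwise we have a $g$-equivariant spectral sequence
\[
E^2_{a,n}=\Tor_a^R(\BF,\BF)\otimes H_n(C')\ \Longrightarrow\ H_{a+n}(\BF\otimes_RC').
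\]
If $a=2i+\delta$ with $\delta\in\{0,1\}$, then $\Tor^R_a(\BF,\BF)$ is a line on which $g$ acts by $\lambda^{pi+\delta}$.

Let $n$ be the top degree with $H_n(C')\ne0$, and let $\theta$ be an eigenvalue on $H_n(C')$. Projective $R$-modules are injective, so $C'$ is homotopy equivalent over $R$ to a complex that vanishes above degree $n$. Hence so does the abutment, and $E^2_{1,n}$ and $E^2_{2,n}$ are killed by incoming differentials. Thus there are eigenvalues $\theta',\theta''$ on $H_*(C')$ with
\begin{align*}
\theta/\theta'&=\lambda^{pi+\delta-1},& 3&\le2i+\delta\le D+2,\\
\theta/\theta''&=\lambda^{p(i'-1)+\delta'},& 4&\le2i'+\delta'\le D+3,
\end{align*}
where $\delta,\delta'\in\{0,1\}$. If $\delta=1$ we use the first quotient, if $\delta'=0$ the second, and otherwise their product. In each case $\lambda^{pj}\in\Gamma(\{\theta,\theta',\theta''\})$ for some $1\le j\le D+2$. The order of $\lambda$ is prime to $p$, so $\lambda^J$ lies in this group too.
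\end{proof}

Call a subgroup $P\le G$ \emph{good} if it is a $p$-group of rank less than $\ell$, for an odd prime $p$ not dividing $t$. For $g\in G$, let $\Sigma(g)$ be the set of eigenvalues of $g$ on $H_*(M;\BC)$. This set is Galois invariant, and Euler's function satisfies $\varphi(m)\ge\sqrt{m/2}$. Hence
\begin{equation}\label{eq:order}
\text{every element of $\Sigma(g)$ has order at most $2b^2$.}
\end{equation}

\begin{lem}\label{lem:good}
Let $P$ be a good $p$-subgroup. Let $g\in G$ have order prime to $p$, normalize $P$, and induce on it an automorphism of order $n$. For each $\zeta\in\Sigma(g)$ there is a nonempty set $\Theta\subseteq\Sigma(g)\cap\zeta\mu_n$ with $|\Theta|\le7\ell$ such that $\lambda^{J^2}\in\Gamma(\Theta)$ for all $\lambda\in\mu_n$.
\end{lem}

\begin{proof}
Let $\BF=\overline{\BF}_p$, and identify its roots of unity with complex ones. As $p\nmid t$, the eigenvalues of $g$ on $H_*(M;\BF)$ form the set $\Sigma(g)$. The element $g^n$ is central in $P\langle g\rangle$. Let $C'$ be its $\zeta^n$-eigenspace in $C\otimes\BF$. This complex is projective over $\BF P$. By Lemma~\ref{lem:frame} its homology is nonzero, and the eigenvalues of $g$ on that homology lie in $\Sigma(g)\cap\zeta\mu_n$.

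By a theorem of Thompson \cite[Theorem 5.3.13]{Go}, $P$ has a characteristic subgroup $P_1$ of exponent dividing $p$ and class at most $2$ on which $g$ still acts with order $n$. Let $Z$ be the center of $P_1$. The groups $Z$ and $P_1/Z$ are elementary abelian of rank less than $\ell$. Let $\Lambda_1$ and $\Lambda_2$ be the groups generated by the eigenvalues of $g$ on $Z\otimes\BF$ and on $(P_1/Z)\otimes\BF$. Since the action is coprime, $\Lambda_1\Lambda_2=\mu_n$.

Apply Lemma~\ref{lem:elementary} to $Z$ and $C'$, and then to $P_1/Z$ and $C'_Z$. Each eigenvalue on $H_*(C'_Z)$ is the product of an eigenvalue on $H_*(C')$ and an element of $\Lambda_1$, because the eigenvalues on $H_*(Z;\BF)$ lie in $\Lambda_1$. We obtain a set $\Theta$ of at most $6\ell$ eigenvalues on $H_*(C')$ such that the $J$-th powers in $\Lambda_1$ lie in $\Gamma(\Theta)$, and those in $\Lambda_2$ lie in $\Gamma(\Theta)\Lambda_1$. Adding $\zeta$ to $\Theta$ finishes the proof.
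\end{proof}

\begin{prop}\label{prop:exponent}
Let $g\in G$ normalize good subgroups $P_1,\dots,P_s$ whose orders are prime to the order of $g$. Let $n_i$ be the order of the automorphism induced on $P_i$. Then $n=\lcm(n_1,\dots,n_s)\le\beta^c$.
\end{prop}

\begin{proof}
For a prime $q$, write $n_{(q)}$ for the $q$-part of $n$. Lemma~\ref{lem:good} and \eqref{eq:order} give $n_{(q)}\le J^2(2b^2)^2$. So the primes $q\le D+2$ contribute at most $\beta^c$. For each prime $q>D+2$ dividing $n$, let $i(q)$ be the last index $i$ such that $n_{(q)}$ divides $n_i$. Let $m_i$ be the product of the numbers $n_{(q)}$ with $i(q)=i$.

We construct $\zeta_0=1,\zeta_1,\dots,\zeta_s\in\Sigma(g)$ with $\zeta_i\in\zeta_{i-1}\mu_{n_i}$. Let $\Theta$ be the set given by Lemma~\ref{lem:good} for $P_i$ and $\zeta_{i-1}$. If $i(q)=i$, then $q\nmid J$, so $n_{(q)}$ divides the order of $\Gamma(\Theta)$. It therefore divides the order of some element of $\Theta$. Hence we can choose $\zeta_i\in\Theta$ so that those $n_{(q)}$ with $i(q)=i$ which divide the order of $\zeta_i$ have product at least $m_i^{1/(7\ell)}$.

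At later steps we multiply by roots of unity whose orders are not divisible by any of these $n_{(q)}$. So each of them still divides the order of $\zeta_s$. That order is thus at least $(m_1\cdots m_s)^{1/(7\ell)}$, and \eqref{eq:order} completes the proof.
\end{proof}

\begin{prop}\label{prop:soluble}
If $G$ is soluble, then $|G:F(G)|\le\beta^c$.
\end{prop}

\begin{proof}
By Gasch\"utz's theorem \cite[III.4.2 and III.4.5]{Hu}, $F(G)/\Phi(G)$ is a direct sum of completely reducible $\BF_pG$-modules $V_p$, and its centralizer in $G$ is $F(G)$. Put $G(p)=G/C_G(V_p)$. Call $p$ good if $F(G)_p$ is good, and bad otherwise.

The module $V_p$ is a quotient of $F(G)_p$. By Corollary~\ref{cor:sections}(a), the product of the $|V_p|$ over the bad primes is at most $\beta^c(2t)^\ell$. The theorem of P\'alfy and Wolf \cite{Pa,Wo} on soluble completely reducible groups gives $|G(p)|\le|V_p|^3$. So $G_1=\bigcap_{p\text{ bad}}C_G(V_p)$ has index at most $\beta^c$.

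For good $p$ we have $\dim V_p<\ell$. By Mal'cev's theorem \cite[Theorem 3.6]{We}, $G(p)$ has a normal subgroup $A(p)$ of index at most $c$ that is triangularizable over $\overline{\BF}_p$. A completely reducible group in characteristic $p$ has no nontrivial normal $p$-subgroup. Hence $A(p)$ is abelian of order prime to $p$. Let $G_2$ be the intersection of the preimages of the groups $A(p)$. Then $G/G_2$ embeds in a product of soluble groups of order at most $c$, so its derived length and its exponent are at most $c$. Corollary~\ref{cor:sections}(b), applied to its derived factors, gives $|G:G_2|\le\beta^c$.

The group $A=(G_1\cap G_2)/F(G)$ embeds in $\prod_{p\text{ good}}A(p)$, so it is abelian. By Corollary~\ref{cor:sections}(b), it remains to bound $n=\exp A$. Let $g$ represent an element of order $n$. For each prime $q$ dividing $n$, choose a good prime $p(q)$ such that the order of $g$ on $V_{p(q)}$ is divisible by the $q$-part $n_{(q)}$. Note that $p(q)\ne q$.

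Color the primes red or blue, independently and uniformly at random. Let $\pi$ be the set of red primes $q$ dividing $n$ for which $p(q)$ is blue. Each $q$ dividing $n$ belongs to $\pi$ with probability $1/4$. So for some coloring $\prod_{q\in\pi}n_{(q)}\ge n^{1/4}$. The $\pi$-part of $g$ has order prime to all the $p(q)$ with $q\in\pi$. It acts on $F(G)_{p(q)}$ with order divisible by $n_{(q)}$. Proposition~\ref{prop:exponent} now gives $n^{1/4}\le\beta^c$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main} for general groups}\label{sec:general}

Soluble subgroups will reduce the theorem to a bound on a permutation group of degree $n\le c\log\beta$. The estimate $n!$ is too weak for a polynomial bound, and soluble subgroups cannot do better, since their orders are at most exponential in $n$. We use Lemma~\ref{lem:norm} with nonsoluble factors instead. To do so, we need to find a large direct product in an arbitrary permutation group.

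Recall the theorem of Praeger and Saxl \cite{PS}: a primitive group of degree $m$ that does not contain $\Alt(m)$ has order less than $4^m$.

\begin{lem}\label{lem:alpha}
If $S\le\Sym(n)$, then $\log|S|\le\alpha(S)+3n$.
\end{lem}

\begin{proof}
The function $\gamma(S)=\log|S|-\alpha(S)$ is additive on extensions. We show by induction on $|S|$ that $\gamma(S)\le3(n-o)$, where $o$ is the number of orbits. Divide a nontrivial orbit into $m\ge2$ blocks that are permuted primitively, and let $N$ be the kernel of the action on them. Then $N$ has at least $o+m-1$ orbits, and $\gamma(S/N)\le m\log4\le3(m-1)$.
\end{proof}

\begin{prop}\label{prop:split}
Every group $T\le\Sym(n)$ has a section $T_1\times\dots\times T_\ell$ such that
\[
\alpha(T_j)\ge\tfrac1\ell\log|T|-cn\qquad\text{for all }j.
\]
\end{prop}

\begin{proof}
Fix $\kappa\ge6$ with $e^{\kappa/4}\ge7\ell$. Choose $H\le T$ maximizing
\[
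\log|H|+\kappa\sum_O|O|^{1/2},
\]
where $O$ runs over the orbits of $H$. Then $\log|H|\ge\log|T|-\kappa n$. We may assume that $H\ne1$.

Divide each nontrivial orbit into $m\ge2$ blocks, of size $s$ say, that are permuted primitively. Let $N$ be the kernel of the action on these blocks. When we pass from $H$ to $N$, the contribution of this orbit to the sum grows by at least $(m-\sqrt m)\sqrt s\ge m\sqrt s/4$, and no contribution decreases. By maximality,
\begin{equation}\label{eq:max}
\log|H:N|\ge\kappa m\sqrt s/4 .
\end{equation}
It follows from the theorem of Praeger and Saxl that $H/N$ is $\Alt(m)$ or $\Sym(m)$. As $|H:N|\le m^m$, we also get $m\ge7\ell$.

If several orbits give the same kernel $N$, then the actions on their blocks are equivalent, and we unite corresponding blocks. This divides the moved points into \emph{classes} $\Delta_i$, where $\Delta_i$ consists of $m_i$ blocks of size $s_i$. The gains from the orbits in one class add up, so \eqref{eq:max} holds for the united blocks. Hence
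\begin{equation}\label{eq:small}
s_i\le(\log m_i)^2 .
\end{equation}
Different classes have different kernels. Therefore the group induced by $H$ on all the blocks contains $\prod_i\Alt(m_i)$.

In each class choose $\ell$ disjoint sets of $u_i=\lfloor m_i/\ell\rfloor\ge7$ blocks. Let $\Omega_j$ be the union, over all classes, of the blocks in the $j$-th set. Take the subgroup of $H$ that preserves every $\Omega_j$, and let $S$ be the group it induces on $\Omega_1\cup\dots\cup\Omega_\ell$. That subgroup has index at most $(\ell+1)^n$. Its kernel on the union has order at most $\prod_i(\ell s_i)!$, which is at most $e^{cn}$ by \eqref{eq:small}. So Lemma~\ref{lem:alpha} gives
\begin{equation}\label{eq:alphaS}
\alpha(S)\ge\log|T|-cn .
\end{equation}

Let $N_j$ be the kernel of $S$ on $\Omega_j$, and let $T_j=\bigcap_{j'\ne j}N_{j'}$. The groups $T_j$ have disjoint supports, so they generate their direct product. They are isomorphic to each other, because elements of $H$ permute the sets $\Omega_j$ arbitrarily.

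Say that a normal subgroup \emph{covers} a nonabelian chief factor $F$ if it does not centralize $F$. This means that $F$ lies below that subgroup in a chief series passing through it. If two normal subgroups cover $F$, then so does their commutator subgroup, and hence their intersection. Since $\bigcap_jN_j=1$, every nonabelian chief factor of $S$ is centralized by some $N_j$. If there is only one such $j$, then the factor is covered by $T_j$. In view of \eqref{eq:alphaS} and the symmetry, it suffices to prove that
\begin{equation}\label{eq:common}
\sum_F\log|F|\le cn ,
\end{equation}
where $F$ runs over the nonabelian chief factors of $S$ centralized by both $N_1$ and $N_2$.

Let $K_j\ge N_j$ be the kernel of the action of $S$ on the set of blocks in $\Omega_j$. The nonabelian chief factors of $S/K_j$ are groups $F_{ij}\cong\Alt(u_i)$, one for each class.

\begin{claim}\label{claim:distribute}
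Let $\mathcal F$ be a set of nonabelian chief factors of $S$ that are covered by $K_j$ but not by $N_j$. Suppose that $U\le S$ normalizes all their simple direct factors. Then these simple factors can be distributed among the classes so that the product of the orders of those assigned to $\Delta_i$ is at most $(s_i!)^{u_i}$, and is at most $s_i!$ whenever $U$ is transitive on the blocks in $\Delta_i\cap\Omega_j$.
\end{claim}

\begin{proof}
Each member of $\mathcal F$ is a direct product of chief factors $F'$ of $K_j$, and each $F'$ is normalized by $U$. For a block $x\subseteq\Omega_j$, let $K_{(x)}\lhd K_j$ be its pointwise stabilizer in $K_j$. The intersection of these subgroups is $N_j$, which centralizes $F'$. So some $K_{(x)}$ centralizes $F'$, and we assign $F'$ to the class $\Delta_i$ containing $x$. The factors centralized by a given $K_{(x)}$ have total order at most $|K_j:K_{(x)}|\le s_i!$. If $U$ is transitive on the blocks in $\Delta_i\cap\Omega_j$, then conjugation by $U$ lets us use the same block $x$ for all factors assigned to $\Delta_i$.
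\end{proof}

Call the class $\Delta_i$ \emph{exceptional} if $N_2$ centralizes $F_{i1}$.

\begin{claim}\label{claim:exceptional}
Summed over the exceptional classes, both $\log|F_{i1}|$ and $u_i\log s_i!$ total at most $cn$.
\end{claim}

\begin{proof}
The group $K_2$ covers every $F_{i1}$, because $S$ induces at least $\prod_{i,j}\Alt(u_i)$ on the blocks. Apply Claim~\ref{claim:distribute} with $j=2$ and $U=S$ to the factors $F_{i1}$ of the exceptional classes. The numbers $\log|F_{i1}|$ assigned to a class $\Delta_k$ sum to at most $\log s_k!$. By \eqref{eq:small},
\[
u_i\log s_i!\le c\,(\log|F_{i1}|)^2\qquad\text{and}\qquad(\log s_k!)^2\le c\,m_k .
\]
Since $\sum_km_k\le n$, both estimates follow.
\end{proof}

A factor $F$ occurring in \eqref{eq:common} is either $F_{i1}$ for an exceptional class, or it is covered by $K_1$. To the factors of the second kind apply Claim~\ref{claim:distribute} with $j=1$ and $U=N_2$. If $\Delta_i$ is not exceptional, then $N_2$ induces on the blocks in $\Delta_i\cap\Omega_1$ a nontrivial normal subgroup of $\Alt(u_i)$ or $\Sym(u_i)$, which is transitive. So these factors contribute at most
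\[
\sum_i\log s_i!+\sum_{\Delta_i\text{ exceptional}}u_i\log s_i! .
\]
Now \eqref{eq:common} follows from \eqref{eq:small} and Claim~\ref{claim:exceptional}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We show that $|G:F(G)|\le\beta^c$. Let $R$ be the soluble radical of $G$. Then $F(R)=F(G)$, so by Proposition~\ref{prop:soluble} it suffices to bound $|G/R|$. The socle of $G/R$ is a product $L_1\times\dots\times L_s$ of nonabelian simple groups, and its centralizer is trivial.

Form a set $\Omega$ as follows. A factor isomorphic to $\Alt(m)$ with $m\ge7$ contributes its $m$ point stabilizers. Each other factor contributes one element, the factor itself. Then $G$ acts on $\Omega$ by conjugation. Put $n=|\Omega|$. Every $L_i$ has even order, and $\Alt(m)$ contains an elementary abelian $2$-group of rank $\lfloor m/2\rfloor-1\ge m/4$. Thus the socle contains one of rank at least $n/4$, and Corollary~\ref{cor:sections}(b) gives
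\begin{equation}\label{eq:n}
n\le c\log\beta .
\end{equation}

Next we bound the product of the orders of the factors that contribute one element. By the classification, each of them has bounded order or is of Lie type. The former contribute at most $\beta^c$, by \eqref{eq:n}. Let $\pi$ be the set of characteristics $p\ge5$ of the latter. A simple group of Lie type in characteristic $p\ge5$ contains $\SL_2(p)$ or $\PSL_2(p)$. It therefore contains a soluble subgroup whose Fitting subgroup has index $(p-1)/2\ge p^{1/3}$. Choose one such subgroup for each $p\in\pi$, and apply Proposition~\ref{prop:soluble} to the preimage of their product in $G$. We obtain $\prod_{p\in\pi}p\le\beta^c$.

By the table of $p$-ranks in \cite[Table 3.3.1]{GLS}, there is an absolute constant $\eta>0$ such that a simple group $L$ of Lie type in characteristic $p$ has an elementary abelian $p$-subgroup of order at least $|L|^\eta$. The product of these subgroups over all factors of Lie type is an abelian section of $G$. Its exponent divides $6\prod_{p\in\pi}p$. So Corollary~\ref{cor:sections}(b) bounds its order by $\beta^c$, and the same follows for the product of the orders of the factors of Lie type.

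Let $G_1$ be the kernel of the action on $\Omega$. It normalizes every $L_i$, and it centralizes the alternating factors of degree at least $7$. Simple groups have two generators, so $|\Aut L_i|\le|L_i|^2$. Hence $|G_1:R|\le\beta^c$.

It remains to bound $T=G/G_1\le\Sym(n)$. Let $H/N=T_1\times\dots\times T_\ell$ be the section given by Proposition~\ref{prop:split}, where $N\lhd H\le G$. By Lemmas~\ref{lem:frame} and~\ref{lem:quotient}, the complex $(C\otimes\BF_2)_N$ has $\ell$ layers. Each is a subquotient of some $H_a(N;L)$ with $a\le D$ and $\dim L\le2^d\dim H_*(M;\BF_2)\le\beta^c$. If $N_2$ is a Sylow $2$-subgroup of $N$, then
\[
\dim H_a(N;L)\le\dim H_a(N_2;\BF_2)\,\dim L\le\beta^c ,
\]
by Lemma~\ref{lem:homology} and Theorem~\ref{thm:rank}(b). As $H_0((C\otimes\BF_2)_H)=\BF_2$, Lemma~\ref{lem:norm} applies. It gives $\dim\Pi(T_j)\le\beta^c$ for some $j$, and then $\alpha(T_j)\le c\log\beta$ by Lemma~\ref{lem:cover}. Proposition~\ref{prop:split} and \eqref{eq:n} now give $\log|T|\le c\log\beta$.
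\end{proof}

\section{Proof of Corollary~\ref{cor:Jordan}}\label{sec:cor}

By Theorem~\ref{thm:main}, it suffices to find an abelian subgroup of $F=F(G)$ whose index divides $d!\,\chi(M)$. Choose an invariant triangulation of $M$, and fix a prime $p$. The number $\chi(M)$ is a signed sum of the sizes of the $F_p$-orbits of simplices, and these sizes are powers of $p$. So one of them divides $\chi(M)$.

The stabilizer in $F_p$ of a simplex in that orbit fixes its barycenter, and it acts faithfully on the tangent space there. Complex representations of $p$-groups are monomial. Hence this stabilizer has an abelian subgroup whose index divides $d!$. Thus $F_p$ has an abelian subgroup whose index is a power of $p$ dividing $d!\,\chi(M)$. The product of these subgroups over all primes is the required subgroup of $F$. \qed

\end{document}
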